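\documentclass[12pt,reqno]{amsart}
\usepackage{fullpage,amssymb,amsmath,amsthm,hyperref}

\newcommand{\A}{\mathbb A}
\newcommand{\bC}{\mathbb C}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cW}{\mathcal W}
\newcommand{\wt}{\widetilde}
\newcommand{\ol}{\overline}
\newcommand{\sw}{\mathsf w}
\newcommand{\sP}{\mathsf P}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\FJ}{FJ}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ind}{ind}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}

\title{The nilpotent orbit of symplectic theta representations}
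\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For an odd integer $r$, we study the theta representation of the $r$-fold cover of $\Sp_{2k}$ over a number field. Locally, we show that it is generic for $2k<r$ at every finite place, including the places dividing $r$. Globally, we prove the conjecture of Friedberg and Ginzburg on the nilpotent orbit attached to it, for all $k$ and all odd $r$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Theta representations are the residues of Borel Eisenstein series on covering groups. They serve as kernels for lifts and for Rankin--Selberg integrals, and for such uses one must know which of their Fourier coefficients vanish. Vanishing can be tested at a single unramified place. Non-vanishing is a global question about residues of Dirichlet series of Gauss sums, which usually have no Euler product. This paper answers it for the symplectic covers of odd degree.

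The group $\SL_2$ shows what is at stake. A genuine form on a cover of $\SL_2$ cannot equal its constant term, so it has some nonzero Whittaker coefficient. On $\Sp_{2k}$ with $k\ge2$ there is no expansion in Whittaker coefficients, and local genericity gives no direct information on global genericity.

Let $r=2l+1\ge3$, and let $F$ be a number field containing the $r$-th roots of unity. Let $\Theta_k$ be the theta representation of the $r$-fold cover of $\Sp_{2k}(\A)$. Denote by $\cO(\Theta_k)$ the set of maximal nilpotent orbits which support a nonzero Fourier coefficient of $\Theta_k$. Write $k=cr+k_0$ with $0\le k_0<r$, and put
\[
\cO_k=\begin{cases}(r^{2c},\,2k_0)&\text{if }k_0\le l,\\ (r^{2c},\,r-1,\,2k_0-r+1)&\text{if }k_0>l.\end{cases}
\]
Friedberg and Ginzburg conjectured that $\cO(\Theta_k)=\{\cO_k\}$ (\cite{FG17}, \cite[Conjecture 1]{FG20}). Their Orbit Conjecture \cite[Conjecture 1]{FG21} adds that $\Theta_l$ is generic for each of the Whittaker characters $\psi_a$, $a\in F^\times$. We prove both statements.

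\begin{Thm}\label{thm:main}
Let $r=2l+1\ge 3$ be odd.
\begin{enumerate}
\item (Local genericity) If $k\le l$, then $\Theta_{k,v}$ is $\psi_a$-generic for every finite place $v$ and every $a\in F_v^\times$.
\item (Global genericity) If $k\le l$, then $\Theta_k$ has a nonzero $\psi_a$-Whittaker coefficient for every $a\in F^\times$.
\item (The orbit) For every $k\geq 1$ we have $\cO(\Theta_k)=\{\cO_k\}$.
\end{enumerate}
\end{Thm}

Friedberg and Ginzburg \cite{FG20} proved that $\cO_k$ is an upper bound, and we use this. They proved (3) for $k\equiv0,\pm1,\pm2,-3\pmod r$, which covers all $k$ only when $r=3$ or $5$. Part (1) is due to Gao \cite{Gao} at the tame places. The local analogue of (3) was conjectured for general groups by Gao--Tsai \cite{GT}. It was proved for large residual characteristic by Karasiewicz--Okada--Wang \cite{KOW}, who point out that the global statement remained open. For covers of $\GL_k$ the global orbit was found by Kazhdan--Patterson \cite{KP} and Cai \cite{Cai19}.

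Our strategy comes from Cai's work on quaternionic Speh representations \cite[Section 6]{Cai21}, which adapts \cite[Theorem II.2.5]{KP}. There one inserts a vector from a Kirillov model at a local place, and concludes that the global Whittaker coefficient cannot miss any local Whittaker datum. This gives global genericity in a base case, and also uniqueness at bad places. Induction in stages gives the general orbit. We apply this argument as it stands to the Levi subgroup $\GL_r$ of $\Sp_{2r}$, and we prove a symplectic version of it. In that version the Fourier expansion along the mirabolic subgroup is replaced by a Fourier--Jacobi descent to a cover of $\SL_2$, as in \cite{GRS11,FG17}, followed by a truncation in the manner of Zagier \cite{Zag}.

In the critical rank $k=l$ the descent meets a pole of the Eisenstein series on $\SL_2$. We then need part (1) at the places dividing $r$. We show that it follows from the positivity of a scalar local coefficient for $\Sp_{2r}$, and we determine the sign by computing a trace. The role of this sign was suggested by the degenerate principal series of Kudla--Rallis \cite{KR}. The trace identities are versions of crossing symmetry for $R$-matrices \cite{Skl}; the link between $R$-matrices and tame covers is due to Brubaker--Buciumas--Bump \cite{BBB}.

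Here is one application. Friedberg and Ginzburg \cite{FG20} construct a theta lift from $r$-fold covers of symplectic groups to $r$-fold covers of split even orthogonal groups. In \cite[Proposition 3]{FG21} they prove the following statement assuming the Orbit Conjecture. It is now unconditional.

\begin{Cor}
Let $\pi$ be an irreducible genuine cuspidal representation of the $r$-fold cover of $\Sp_{2n}(\A)$. Its lift to the $r$-fold cover of $\SO_{2n+r+1}(\A)$ is globally generic if and only if $\pi$ is globally generic. In particular, the lift of a generic $\pi$ is nonzero.
\end{Cor}

Section \ref{sec:prelim} fixes notation and lists the results we quote. Sections \ref{sec:local}, \ref{sec:global} and \ref{sec:orbit} prove parts (1), (2) and (3) of Theorem \ref{thm:main}. Appendix \ref{app} contains the Kirillov model argument for $\GL_k$.

\section{Preliminaries}\label{sec:prelim}

Fix a nontrivial character $\psi$ of $F\backslash\A$ and an embedding of $\mu_{2r}(F)$ in $\bC^\times$. All Archimedean places of $F$ are complex. We use the following notation.
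\begin{itemize}
\item $G_k=\Sp_{2k}$, with simple roots $\alpha_i=e_i-e_{i+1}$ $(i<k)$ and $\alpha_k=2e_k$, and with maximal unipotent subgroup $U=U_k$.
\item $\wt G_k^{(n)}$ is the $n$-fold cover, for $n\in\{r,2r\}$. The $2r$-fold cover is the fibre product of the $r$-fold and the double cover. A tilde denotes the inverse image in the cover in use, which is the $r$-fold cover unless stated otherwise. Unipotent subgroups and $G_k(F)$ are lifted canonically.
\item $x_\alpha(t)$, $w_\alpha(t)=x_\alpha(t)x_{-\alpha}(-t^{-1})x_\alpha(t)$ and $h_\alpha(t)=w_\alpha(t)w_\alpha(1)^{-1}$ are Steinberg's elements of the cover.
\item $P=MN$ is the standard parabolic subgroup with $M=\GL_1\times G_{k-1}$. We write $N_k$ for $N$ when needed.
\item $H\simeq\SL_2$ is the subgroup with roots $\pm2e_1$, and $T$ is its diagonal torus. We put $h(t)=h_{2e_1}(t)$, $w=w_{2e_1}(1)$ and $n(y)=x_{2e_1}(y)$.
\item $\psi_a(u)=\psi(u_{\alpha_1}+\dots+u_{\alpha_{k-1}}+au_{\alpha_k})$ for $u\in U$.
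\item For $a\in F^\times$, $S_0$ is the set of finite places at which $2r$ or $a$ is not a unit or $\psi$ is ramified.
\end{itemize}
Automorphic functions are smooth, genuine and of uniform moderate growth, and $g\phi$ denotes a right translate. We write $\phi_N$ for the constant term of $\phi$ along $N$ and $W_\phi$ for its $\psi_a$-Whittaker function. We write $W^0_\phi$ for the $\psi_a$-coefficient of $\phi_N$ along $U_{k-1}$.

\subsection{The torus}

Let $K=F_v$ be non-Archimedean. Then $h(t)h(t')=(t,t')h(tt')$, where $(\ ,\ )$ is the $r$-th Hilbert symbol or its inverse. Since $-1$ is an $r$-th power, $(t,t)=1$. The symbol is non-degenerate on $\mathcal A=K^\times/K^{\times r}$. So $\wt T$ has a unique irreducible genuine representation $V=V_v$ which is trivial on $h(K^{\times r})$. It is unitary, of dimension $d=|\mathcal A|^{1/2}$. Let $\tau(t)$ be the action of $h(t)$. The operators $\tau(t)$, $t\in\mathcal A$, form an orthogonal basis of $\End V$, and $\tau(t^{-1})=\tau(t)^{-1}$. Put
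\begin{equation}\label{eq:wP}
\sw=\frac1d\sum_{t\in\mathcal A}\tau(t),\qquad \sP=\frac1d\sum_{t\in\mathcal A}\tau(t)\otimes\tau(t)^{-1}.
\end{equation}
Then $\sP$ is the flip of $V\otimes V$, and one checks directly that
\[
\sw\tau(t)=\tau(t)^{-1}\sw,\qquad \sw^2=1,\qquad \tr(\tau(t)\sw)=1.
\]

The elements $h_{2e_i}(t)$ commute for distinct $i$, and $h_{\alpha_i}(t)=h_{2e_i}(t)h_{2e_{i+1}}(t)^{-1}$ for $i<k$. Hence the normalizer of the maximal torus in $\wt G_k$ has a representation $\varrho$ on $V^{\otimes k}$, defined as follows. The element $h_{2e_i}(t)$ acts by $\tau(t)$ on the $i$-th factor. For $i<k$, the element $w_{\alpha_i}(1)$ acts by $\sP$ on the factors $i,i+1$. The element $w_{\alpha_k}(1)$ acts by $\sw$ on the last factor. At a complex place we put $V=\bC$.

\subsection{Theta representations}

For $x\in\bC^k$, let $I(x)$ be the normalized principal series induced from $\varrho\otimes\prod|t_i|^{x_i/r}$. Note the division by $r$. The local theta representation $\Theta_{k,v}$ is the image of the long intertwining operator on $I(k,k-1,\dots,1)$. The same construction on the Levi subgroup $\wt{\GL}_k$ gives $\Theta^{\GL}_{k,v}$. The residues of the Borel Eisenstein series at this point span $\Theta_k$ and $\Theta_k^{\GL}$. We work with smooth completions, and put $\Theta_0=\bC$.

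The following properties are standard; see \cite[Chapter II]{KP} and \cite[Section 2]{FG17}.

\begin{Prop}\label{prop:theta}
The representations $\Theta_k\simeq\otimes_v\Theta_{k,v}$ and $\Theta_k^{\GL}\simeq\otimes_v\Theta^{\GL}_{k,v}$ are irreducible. Consider a standard parabolic subgroup with Levi part $\GL_{k_1}\times\dots\times\GL_{k_c}\times G_{k_0}$. The constant term along it embeds $\Theta_k$ in the representation induced from a twist of
\[
\Theta^{\GL}_{k_1}\otimes\dots\otimes\Theta^{\GL}_{k_c}\otimes\Theta_{k_0}.
\]
This embedding is the tensor product of the local ones given by induction in stages. In particular, $\phi_N(h(t)g)=|t|^{k-k/r}\phi_N(g)$ for $\phi\in\Theta_k$ and $t\in\A^{\times r}$.
\end{Prop}

We also use the Plancherel measure in rank one, which is known in every residual characteristic (\cite[Theorem I.2.6]{KP}, \cite[Section 5]{Szp}). Let $n\in\{r,2r\}$, and consider a principal series of the $n$-fold cover of $\SL_2(K)$ whose inducing data restrict to $h(t^n)\mapsto\eta(t)|t|^{ns}$. The composite of the two intertwining operators is a nonzero constant times
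\begin{equation}\label{eq:planch}
\frac{L(ns,\eta)\,L(-ns,\eta^{-1})}{L(1+ns,\eta)\,L(1-ns,\eta^{-1})}.
\end{equation}

\subsection{Fourier--Jacobi coefficients}

Let $\{n,n'\}=\{r,2r\}$ and $k=j+m$. Let $\omega$ be the Weil representation attached to $\psi(a\,\cdot)$, with theta series $\theta_\Phi$ for $\Phi\in\mathcal S(\A^m)$. Let $U_{k,j}$ be the unipotent radical of the standard parabolic subgroup with Levi part $\GL_1^j\times G_m$. For an automorphic function $\phi$ on $\wt G_k^{(n)}(\A)$, put
\[
\FJ_j(\phi,\Phi)(g)=\int_{U_{k,j}(F)\backslash U_{k,j}(\A)}\phi(ug)\,\ol{\theta_\Phi(\ell(u)g)\,\psi(u_{\alpha_1}+\dots+u_{\alpha_{j-1}})}\,du,
\]
where $\ell$ is the projection to the Heisenberg group. This is an automorphic function on $\wt G_m^{(n')}(\A)$. We have $\FJ_0=\phi\,\ol{\theta_\Phi}$ and $\FJ_k=W_\phi(1)$.

Suppose that $j,m\ge1$. To write down the constant term of $\FJ_j(\phi,\Phi)$, we move $\GL_1^j$ to the coordinates $2,\dots,j+1$ by a rational Weyl element. This only translates $\phi$, and now $H\subset G_m$. For $x=(x_2,\dots,x_{j+1})\in\A^j$ we also write $x$ for $\prod_ix_{e_i-e_1}(x_i)$. For $g\in\wt H(\A)$, $g'\in\wt G_{m-1}(\A)$, $\Phi_1\in\mathcal S(\A)$ and $\Phi_2\in\mathcal S(\A^{m-1})$ we have
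\begin{multline}\label{eq:ct}
\FJ_j(\phi,\Phi_1\otimes\Phi_2)_{N_m}(gg')=\int_{\A^j}\ol{\omega(g)\Phi_1(x_{j+1})}\\
\times\Big(\FJ_j\big((xg\phi)_{N_k},\Phi_2\big)(g')+\sum_{\xi\in F^\times}\FJ_{j+1}\big(h(\xi)xg\phi,\Phi_2\big)(g')\Big)dx.
\end{multline}
The two coefficients on the right are in standard position, on $G_{k-1}$ and $G_k$ respectively. This is \cite[Theorem 7.8]{GRS11}. One unfolds the theta series, exchanges the root $e_i-e_1$ with $e_1-e_{i+1}$ for $2\le i\le j$, and expands along $e_1-e_2$. Only unipotent and rational elements occur, so the formula holds on covers; compare \cite[Section 4]{FG17}.

Let $\cW(g)=\FJ_j((g\phi)_{N_k},\Phi_2)(g')$. The commutator relations give
\begin{equation}\label{eq:comm}
\begin{aligned}
\cW(x\,x_{e_1+e_{j+1}}(c)\,g)&=\psi(\pm2ac\,x_{j+1})\,\cW(xg),\\
\cW(x\,x_{e_1-e_{i+1}}(c)\,g)&=\psi(\pm c\,x_i)\,\cW(xg)\quad\text{if }2\le i\le j\text{ and }x_{i+1}=\dots=x_{j+1}=0.
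\end{aligned}
\end{equation}
We use two standard consequences, valid for any function $\cW$ of uniform moderate growth satisfying \eqref{eq:comm}.
\begin{enumerate}
\item[(E1)] The function $x\mapsto\cW(xg)$ is rapidly decreasing. At a finite place it has compact support, and this support is integral if the data are unramified.
\item[(E2)] Let $x$ and $g$ range over the points over a given set of places. If the integral $\int\cW(xg)\ol{\Phi_1(x_{j+1})}\,dx$ vanishes for all $g$ and $\Phi_1$, then $\cW(1)=0$.
\end{enumerate}
For (E1), apply \eqref{eq:comm}, or its derivative in $c$, to $x_{j+1},x_j,\dots,x_2$ in turn. For (E2), varying $\Phi_1$ sets $x_{j+1}=0$, and Fourier inversion in $c$ then sets $x_j,\dots,x_2$ equal to $0$.

\subsection{Nilpotent orbits}

We say that an orbit \emph{occurs} in an automorphic representation $\pi$ of $\wt G_k(\A)$ if some Fourier coefficient attached to it is nonzero on $\pi$. We quote three results.
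\begin{enumerate}
\item[(O1)] Every orbit occurring in $\Theta_k$ is $\le\cO_k$ (\cite[Section 4]{FG20}, restated in \cite[Theorem 3]{FG21}). In particular $\FJ_{l+1}$ vanishes on $\Theta_k$, since it contains a coefficient for $(r+1,1^{2k-r-1})$ as an inner integral.
\item[(O2)] If $j\ge m$ and some $\FJ_j(\phi,\Phi)$ with $\phi\in\pi$ has a nonzero Whittaker coefficient, then $(2j,2m)$ occurs in $\pi$ (\cite[Lemma 2.6]{GRS03}, \cite[Lemma 3.1]{JL}). The proof is by root exchange and applies to all covers.
\item[(O3)] If the coefficient attached to a Whittaker pair is nonzero on $\pi$, then the orbit of the nilpotent element of the pair occurs in $\pi$ (\cite[Theorem C]{GGS17}; see \cite[Section 8]{GGS21} for covers). This applies to a constant term followed by a Fourier coefficient attached to an orbit of the Levi subgroup.
\end{enumerate}

\section{Local Whittaker models}\label{sec:local}

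In this section $K=F_v$ is non-Archimedean, with residue field of order $q$, and $a\in K^\times$. The measure $dt$ is self-dual for $\psi=\psi_v$, and $d^\times t=dt/|t|$.

\subsection{Intertwining operators}

For every $x$, the Jacquet integral
\[
f\mapsto\varrho(\dot w_0)\int_Uf(\dot w_0^{-1}u)\psi_a^{-1}(u)\,du
\]
identifies the twisted Jacquet module $I(x)_{U,\psi_a}$ with $V^{\otimes k}$ (\cite{CS}, \cite[I.3]{KP}). For a Weyl element $\sigma$, the intertwining operator $f\mapsto\varrho(\dot\sigma)\int f(\dot\sigma^{-1}u\,\cdot)\,du$ therefore induces $A_\sigma(x)\in\End V^{\otimes k}$.

Let $\sigma$ be the reflection in a simple root $\alpha$. Then $A_\sigma(x)$ depends only on $y=\langle x,\alpha^\vee\rangle$. The identity $x_{-\alpha}(t^{-1})=x_\alpha(t)w_\alpha(-t)x_\alpha(t)$ gives the following formulas, for $\alpha_i$ with $i<k$ and for $\alpha_k$ respectively:
\begin{equation}\label{eq:A}
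A_i(y)=\int\psi(t)|t|^{y/r}\,\big(\tau(t)\otimes\tau(t)^{-1}\big)\sP\,d^\times t,\qquad
A_*(y)=\int\psi(at)|t|^{y/r}\,\tau(t)\sw\,d^\times t.
\end{equation}
Here $A_i$ acts on the factors $i,i+1$, and $A_*$ acts on the last factor. The integrals are taken over large balls and converge for $\operatorname{Re}y>0$.

These operators have at most simple poles, at $q^{-y}=1$. By \eqref{eq:wP}, their residues at $y=0$ are positive scalars. Define $R_i$ and $R_*$ by
\[
A(y)=\kappa\,\frac{1-q^{-1-y}}{1-q^{-y}}\,R(y),
\]
where in each case $\kappa>0$ is chosen so that $R(0)=1$. Then \eqref{eq:planch} gives $R(y)R(-y)=1$. Products of these operators define $R_\sigma(x)$, and
\begin{equation}\label{eq:cocycle}
R_{\sigma\sigma'}(x)=R_\sigma(\sigma'x)R_{\sigma'}(x)\qquad\text{for all }\sigma,\sigma'.
\end{equation}

On the real line, $R(y)$ has at most a simple pole at $y=-1$ and no other pole. It is invertible for $y\ne\pm1$, and it is a positive multiple of $A(y)$ for $y>0$. It is Hermitian, as one sees by replacing $t$ with $-t$ in \eqref{eq:A}. Hence
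\begin{equation}\label{eq:adj}
R_\sigma(x)^*=R_{\sigma^{-1}}(-\sigma x)\qquad\text{for real }x.
\end{equation}

Let $E_k$ be $R_\sigma(k,\dots,1)$ for the longest permutation $\sigma$, and put
\[
\Lambda^k=\operatorname{im}E_k,\qquad\Xi^k=\operatorname{im}R_{-1}(k,\dots,1).
\]
By exactness and heredity of twisted Jacquet modules, $\Xi^k=(\Theta_{k,v})_{U,\psi_a}$, and $\Lambda^k$ is isomorphic to the corresponding module of $\Theta^{\GL}_{k,v}$. The following facts come from \eqref{eq:cocycle}, by choosing suitable reduced words.
\begin{itemize}
\item We have $\Lambda^k\subset\Lambda^i\otimes\Lambda^{k-i}$ and $\Xi^k\subset V\otimes\Xi^{k-1}$. The space $\Lambda^k$ lies in the image of each $R_i(1)$. The space $\Xi^k$ lies in these images and in that of $R_*(1)$.
\item The operator which moves one coordinate leftwards across $(b,b+1,\dots,b+m-1)$ maps $\Lambda^m\otimes V$ to $V\otimes\Lambda^m$.
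\item Put $\sigma_k(x_1,\dots,x_k)=(-x_k,\dots,-x_1)$, and let $x(z)=(z-\frac{k-1}2,\dots,z+\frac{k-1}2)$, increasing in steps of $1$. Then $\sigma_kx(z)=x(-z)$, and $R_{\sigma_k}(x(z))$ preserves $\Lambda^k$.
\end{itemize}
Let $C_k(z)$ be the restriction of $R_{\sigma_k}(x(z))$ to $\Lambda^k$. Then
\begin{equation}\label{eq:C}
C_k(z)E_k=R_{-1}\big(z+\tfrac{k-1}2,\dots,z-\tfrac{k-1}2\big),\qquad\Xi^k=C_k\big(\tfrac{k+1}2\big)\Lambda^k.
\end{equation}

\subsection{Partial traces}

Let $\tr_1$ denote the trace over the first tensor factor.

\begin{Lem}\label{lem:trace}
Let $0<y<r$.
\begin{enumerate}
\item Both $\tr_1A_1(y)$ and the trace of $A_*(y)$ on $V$ are positive scalars.
\item For $X\in\End V^{\otimes(k-1)}$ we have $\tr_1\big[A_1(y)(1\otimes X)A_1(r-y)\big]=1\otimes\tr_1X$.
\end{enumerate}
\end{Lem}

\begin{proof}
We have $\tr_1[(\tau(t)\otimes\tau(t)^{-1})\sP]=1$ and $\tr(\tau(t)\sw)=1$. So both traces in (1) are positive multiples of $(1-q^{y/r-1})/(1-q^{-y/r})$.

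For $b\in\mathcal A$, let $g_y(b)$ be the integral of $\psi(t)|t|^{y/r}d^\times t$ over $bK^{\times r}$. By Tate's local functional equation, for every character $\chi$ of $\mathcal A$,
\[
\Big(\sum_bg_y(b)\chi(b)\Big)\Big(\sum_bg_{r-y}(b)\chi(b)^{-1}\Big)=\chi(-1)=1.
\]
Thus $\sum_bg_y(cb)g_{r-y}(b)$ is $1$ for $c=1$ and $0$ otherwise. It suffices to prove (2) for $X\in\End V$. The left side is then
\[
\sum_{b,b'}g_y(b')g_{r-y}(b)\,\tr\big(X\tau(b)^{-1}\tau(b')\big)\,\tau(b')^{-1}\tau(b).
\]
Put $b'=cb$. The two Hilbert symbols cancel, so the operator in the summand is $\tr(X\tau(c))\tau(c)^{-1}$. The sum equals $\tr X$.
\end{proof}

Put $B_k=A_{k-1}(1)A_{k-2}(2)\cdots A_1(k-1)$. Since $E_k$ is a positive multiple of $B_k(1\otimes E_{k-1})$, the operator $B_k$ maps $V\otimes\Lambda^{k-1}$ onto its subspace $\Lambda^k$.

\begin{Prop}\label{prop:B}
For $1\le k\le r$, the trace of $B_k$ on $V\otimes\Lambda^{k-1}$ is positive. In particular $\Lambda^k\ne0$.
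\end{Prop}

\begin{proof}
For $k=1$ the trace is $d$. For $k>1$ we have $B_k=(1\otimes B_{k-1})A_1(k-1)$. By Lemma \ref{lem:trace}(1), the trace is a positive multiple of that of $B_{k-1}$ on $\Lambda^{k-1}$. The latter equals the trace of $B_{k-1}$ on $V\otimes\Lambda^{k-2}$.
\end{proof}

\subsection{The tame case}

Let $\Upsilon\subset\Xi^{l-1}$ be the span of the vectors $(\nu\otimes1)\xi$, where $\nu\in V^*$ and $\xi\in\Xi^l$. The computation below is that of \cite[I.3]{KP} and \cite{Gao}.

\begin{Lem}\label{lem:tame}
Suppose that $r$ and $a$ are units and $\psi$ is unramified. Then $\dim\Lambda^r\le1$. If $\Xi^l\ne0$, then $\Upsilon=\Xi^{l-1}$.
\end{Lem}

\begin{proof}
Let $\varpi$ be a uniformizer, and let $b_0\in V$ be a nonzero vector fixed by the units. The vectors $\tau(\varpi)^ib_0$ form a basis of $V$. Their tensor products form a basis $b_\mu$ of $V^{\otimes k}$, indexed by $\mu\in(\bZ/r)^k$. For a simple root $\alpha$ and a unit $u$,
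\[
\varrho(w_\alpha(\varpi^mu))b_\mu=\chi_\alpha(u)^{m-\langle\alpha,\mu\rangle}\,b_{s_\alpha\mu+m\alpha^\vee},
\]
where $\chi_\alpha$ is a tame character of order $r$. Let $p\equiv\langle\alpha,\mu\rangle$ with $0\le p<r$, and put $\mu'=s_\alpha\mu-\alpha^\vee$. By \eqref{eq:A}, the operator $A(1)$ attached to $\alpha$ sends $b_\mu$ to
\[
q^{-p/r}b_\mu+q^{1/r-1}\,\mathfrak g(\chi_\alpha^{-1-p})\,b_{\mu'}.
\]
Here $\mathfrak g$ is the Gauss sum, so $\mathfrak g(1)=-1$ and $\mathfrak g(\chi)\mathfrak g(\chi^{-1})=q$ for nontrivial $\chi$ of odd order. If $\mu'=\mu$, this vector is zero. Otherwise $A(1)$ has rank one on the span of $b_\mu$ and $b_{\mu'}$, and its image is spanned by a vector with both coordinates nonzero.

After translating the indices by $(k-\frac12,\dots,\frac12)$, the maps $\mu\mapsto\mu'$ generate the usual action of signed permutations on $(\bZ/r)^k$. Consider the coordinates of a vector of $\Xi^k$ along one orbit. Any one of them determines the others, and they are all zero or all nonzero. They are zero if some point of the orbit is fixed by a reflection. The same holds for $\Lambda^k$ and orbits of permutations.

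For $\Lambda^r$ only one orbit survives, that of tuples with distinct entries. For $\Xi^l$ only the orbit of $(1,\dots,l)$ survives. For $\Xi^{l-1}$ there are $l$ orbits, each obtained by omitting one pair $\pm i$. Given $0\ne\xi\in\Xi^l$, fixing the first index to be $i$ gives a nonzero vector of $\Upsilon$ supported on the $i$-th of these orbits. These vectors span $\Xi^{l-1}$.
\end{proof}

The next result is proved by a global argument in Appendix \ref{app}. From this section, that argument uses only Proposition \ref{prop:B} and the first assertion of Lemma \ref{lem:tame}.

\begin{Prop}\label{prop:unique}
At every finite place, $\dim\Lambda^r=1$.
\end{Prop}

In particular, $C_r(z)$ is a scalar.

\subsection{The sign of the local coefficient}

\begin{Lem}\label{lem:inj}
The operator $R_1(0)R_2(1)\cdots R_m(m-1)$ maps $\Lambda^m\otimes V$ injectively into $V\otimes\Lambda^m$.
\end{Lem}

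\begin{proof}
The factors $R_i(i-1)$ with $i\ge3$ are invertible and do not involve the first two tensor factors. So it suffices to show that $R_2(1)$ is injective on $\Lambda^2\otimes V$. The operator $R_1(\epsilon)R_2(1+\epsilon)$ maps $\Lambda^2\otimes V$ to $V\otimes\Lambda^2$, and its inverse is $R_2(-1-\epsilon)R_1(-\epsilon)$. Up to sign, the residue of this inverse at $\epsilon=0$ is the residue of $R_2$ at $-1$. Since $R_2(-y)R_2(y)=1$, this residue kills $\operatorname{im}R_2(1)=V\otimes\Lambda^2$. The inverse is therefore holomorphic at $\epsilon=0$ on $V\otimes\Lambda^2$, which proves the claim.
\end{proof}

\begin{Lem}\label{lem:parity}
Both $C_{r-1}(z)$ and $C_r(z)$ are holomorphic at $z=0$. We have $C_{r-1}(0)=1$ and $C_r(0)=\pm1$. If $\Xi^l=0$, then $C_r(0)=-1$.
\end{Lem}

\begin{proof}
Let $k$ be $2l$ or $2l+1$. Terms in square brackets below are present only for $k=2l+1$. Let $\sigma'$ act as $\sigma_l$ on the last $l$ coordinates. Let $\sigma''$ be the permutation for which
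\[
\sigma''\sigma'(x)=(-x_k,\,x_1,\,-x_{k-1},\,x_2,\,\dots,\,-x_{k-l+1},\,x_l,\,[x_{l+1}]).
\]
Then $\sigma''\sigma'\sigma_k=s_1s_3\cdots s_{2l-1}[s_k]\,\sigma''\sigma'$, where the $s_i$ are the simple reflections. Let $L(z)$ be the restriction of $R_{\sigma''\sigma'}(x(z))$ to $\Lambda^k$. By \eqref{eq:cocycle},
\begin{equation}\label{eq:L}
L(-z)\,C_k(z)=R_1(-2z)R_3(-2z)\cdots R_{2l-1}(-2z)\,[R_*(z)]\,L(z).
\end{equation}
The operator in front of $L(z)$ equals $1$ at $z=0$.

We examine the two factors of $L(z)$. The first, $R_{\sigma'}(x(z))$, maps $\Lambda^k$ into $\Lambda^{k-l}\otimes V^{\otimes l}$. The second, $R_{\sigma''}(\sigma'x(z))$, moves the last $l$ coordinates to the left, one at a time. At $z=0$ the $i$-th step moves a coordinate equal to $x_i$ across $(x_i,x_i+1,\dots,x_{k-l})$. By Lemma \ref{lem:inj} and the inclusions $\Lambda^m\subset V\otimes\Lambda^{m-1}$, the second factor is holomorphic at $z=0$ and injective there on $\Lambda^{k-l}\otimes V^{\otimes l}$.

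The first factor is a product of operators $R_*(x_i)$ and $R(x_i+x_j)$, where $k-l<i<j\le k$ in the second case and $k-l<i\le k$ in the first. If $k=2l$, these $x_i$ equal $\frac12,\dots,l-\frac12$ at $z=0$. All the operators are then invertible, so $L(0)$ is injective. Now \eqref{eq:L} shows that $C_{r-1}$ is holomorphic at $0$ with value $1$.

If $k=2l+1$, these $x_i$ equal $1,\dots,l$ at $z=0$. The only operator that can fail to be invertible is $R_*(1+z)$, and its inverse has at most a simple pole. So $L(z)$ vanishes on the line $\Lambda^r$ to order $\nu\in\{0,1\}$, and \eqref{eq:L} gives $C_r(0)=(-1)^\nu$. By \eqref{eq:C}, the operator $R_{\sigma'}(x(0))$ maps $\Lambda^r$ into $\Lambda^{l+1}\otimes\Xi^l$. Thus $\Xi^l=0$ forces $\nu=1$.
\end{proof}

\begin{Prop}\label{prop:sign}
We have $C_r(0)=1$.
\end{Prop}

\begin{proof}
Let $0<z<\frac12$. The rank one factors of $C_r(z)$ have arguments in $z+\bZ$ or $2z+\bZ$, so $C_r(z)$ is finite and nonzero. By \eqref{eq:adj} and \eqref{eq:C}, both $E_r$ and $C_r(z)E_r$ are Hermitian, so $C_r(z)$ is real. It is therefore enough to show that $C_r$ is holomorphic and positive at $z=\frac12$.

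The element $\sigma_r$ changes the sign of the last coordinate, moves it to the front, and then applies $\sigma_{r-1}$ to the other coordinates. Hence, on $\Lambda^r$,
\[
C_r(z)=\big(1\otimes C_{r-1}(z-\tfrac12)\big)\,R_1(2z)R_2(2z+1)\cdots R_{r-1}(2z+r-2)\,R_*(z+l).
\]
By Lemma \ref{lem:parity}, this is holomorphic at $z=\frac12$, where the first factor is $1$. Consider
\[
Q=A_1(1)A_2(2)\cdots A_{r-1}(r-1)\;A_*(r/2)\;A_{r-1}(1)\cdots A_2(r-2)A_1(r-1).
\]
The product to the right of $A_*$ is $B_r$, which maps $V\otimes\Lambda^{r-1}$ onto $\Lambda^r$. So there is $c>0$ such that
\[
Q=c\,C_r(\tfrac12)\,B_r\qquad\text{on }V\otimes\Lambda^{r-1}.
\]
The two arguments of each $A_i$ in $Q$ add up to $r$. Applying Lemma \ref{lem:trace}(2) $r-1$ times, we see that $\tr_1Q$ is the positive scalar $\tr_V A_*(r/2)$. Thus $Q$ has positive trace on $V\otimes\Lambda^{r-1}$. So does $B_r$, by Proposition \ref{prop:B}. Hence $C_r(\frac12)>0$.
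\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(1)]
Lemma \ref{lem:parity} and Proposition \ref{prop:sign} give $\Xi^l\ne0$. Since $\Xi^l\subset V^{\otimes(l-k)}\otimes\Xi^k$, we have $\Xi^k\ne0$ for all $k\le l$.
\end{proof}

\section{Global Whittaker coefficients}\label{sec:global}

Fix $a\in F^\times$. Throughout this section $S$ is a finite set of finite places, possibly empty.

\subsection{An observation in rank one}

We work on $\wt H^{(n)}(\A)$, with $n\in\{r,2r\}$. For a finite set of places $\Sigma$, put
\[
M_\Sigma f(g)=\int_{F_\Sigma}f(w_\Sigma\, n(y)\,g)\,dy.
\]

\begin{Lem}\label{lem:sl2}
Suppose that $s>1/n$, or that $n=2r$ and $s=1/n$. Let $\varphi$ be an automorphic function on $\wt H^{(n)}(\A)$. Let $f$ be a smooth genuine function, left invariant under $T(F)n(\A)$, with
\[
f(h(t)g)=|t|^{1+s}f(g)\qquad(t\in\A^{\times2r}).
\]
Assume that $\varphi-f$ is rapidly decreasing on Siegel sets, and that $\varphi_N=f$ on $\wt T(F_S)\wt H(\A^S)$. Let $\Sigma\supset S$ contain the places dividing $2r\infty$ and those where $\varphi$ or $f$ is ramified. Then $M_\Sigma f=0$ on $\wt T(F_S)\wt H(F_{\Sigma\smallsetminus S})$.
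\end{Lem}

\begin{proof}
Let $\mathbf K$ be the standard maximal compact subgroup. The hypotheses are preserved by projection to $\mathbf K_\infty$-types, so we may assume that $\varphi$ and $f$ are $\mathbf K$-finite.

For a Hecke character $\eta$ with $\eta^2=1$, let $I(\eta,u)$ be the space of genuine functions on $T(F)n(\A)\backslash\wt H(\A)$ on which $h(t^n)$ acts on the left by $\eta(t)|t|^{n(1+u)}$. Then $f$ is a finite sum of functions $f_\eta\in I(\eta,s)$, and only $\eta=1$ occurs if $n=2r$. Fix $\eta$. We identify the spaces $I(\eta,u)$ by restriction to $\wt T(\A)^1\mathbf K$, and let $\langle\ ,\ \rangle$ be the usual inner product there. On vectors unramified outside $\Sigma$, the Gindikin--Karpelevich formula expresses the global intertwining operator as
\[
M(u)=c(u)M_\Sigma(u),\qquad c(u)=\frac{L^\Sigma(nu,\eta)}{L^\Sigma(nu+1,\eta)}.
\]
The integral $M_\Sigma(u)$ converges for $\operatorname{Re}u>0$. At $u=s$ the function $c(u)$ is finite and nonzero, or has a simple pole.

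Let $f^+$ be the product of $f$ with the characteristic function of the set of height $>1$. The function
\[
\varphi^\flat(g)=\varphi(g)-\sum_{\gamma\in T(F)n(F)\backslash H(F)}f^+(\gamma g)
\]
is rapidly decreasing. Let $f'$ be $\mathbf K$-finite and unramified outside $\Sigma$, with Eisenstein series $E(f',u)$. For large $\operatorname{Re}u$ and suitable measures, the usual unfolding gives
\begin{equation}\label{eq:zagier}
\int\varphi^\flat\,\ol{E(f',\bar u)}=\langle m(u),f'\rangle+\frac{\langle f_\eta,f'\rangle}{u+s}-\frac{\langle M(u)f_\eta,f'\rangle}{u-s}.
\end{equation}
Here $m(u)$ is the Mellin transform of $\varphi_N-f$ along $h(\A^{\times n})$, against $\eta(t)|t|^{n(u-1)}$. The middle term is the contribution of $f-f^+$. The last term is the contribution of the big cell to the constant term of the sum over $\gamma$.

The functions $m(u)$, $f_\eta$ and $M(u)f_\eta$ lie in a fixed finite-dimensional space. Let $g\in\wt T(F_S)\wt H(F_{\Sigma\smallsetminus S})$. By the Iwasawa decomposition we may assume that $g\in\wt T(\A)^1\mathbf K$. Choose $f'$ to represent evaluation at $g$ on that space. Then $\langle m(u),f'\rangle=m(u)(g)=0$ by hypothesis, and \eqref{eq:zagier} continues meromorphically in $u$.

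The poles of $E(f',u)$ with $\operatorname{Re}u>0$ are those of its constant term \cite[Chapter IV]{MW}. So at $u=s$ the left side of \eqref{eq:zagier} has a pole of order at most that of $c(u)$. The right side has a pole of higher order unless $M_\Sigma f_\eta(g)=0$.
\end{proof}

\subsection{Kirillov vectors}

We call an automorphic function $\phi$ on $\wt G_k^{(n)}(\A)$ \emph{adapted} to $S$ if $\phi_N$ is supported on $\wt P(F_S)w_S\Omega\cdot\wt G_k(\A^S)$ for some compact $\Omega\subset N(F_S)$. The non-open Bruhat cells carry no $\psi_a$-coinvariants \cite[Section 1]{CS}. Hence any $\phi$ becomes adapted after averaging against $\psi_a^{-1}$ over a large compact open subgroup of $U(F_S)$. This changes neither the image of $\phi$ in the $(U(F_S),\psi_a)$-coinvariants nor the values of $W_\phi$ on $\wt G_k(\A^S)$.

For adapted $\phi$ and $g\in\wt T(F_S)\wt G_k(\A^S)$, put
\[
\cJ_\phi(g)=\int_{N(F_S)}W_\phi^0(g\,w_S\,u)\,\psi_a^{-1}(u)\,du.
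\]
If $S$ is empty, every $\phi$ is adapted and $\cJ_\phi=W_\phi^0$.

\begin{Prop}\label{prop:key}
Let $\{n,n'\}=\{r,2r\}$. Let $\phi$ be an automorphic function on $\wt G_k^{(n)}(\A)$, adapted to $S$, with
\[
\phi_N(h(t)g)=|t|^{k+s-1/2}\phi_N(g)\qquad(t\in\A^{\times2r}).
\]
If $k=1$, assume that $h(-1)_v$ fixes $\phi$ for $v\in S$. Assume one of the following.
\begin{enumerate}
\item[(i)] $1/n'<s<1$.
\item[(ii)] $n'=2r$, $s=1/n'$, $S\supset S_0$, and $\phi$ is unramified at the finite places outside $S$.
\end{enumerate}
If $W_\phi=0$ on $\wt G_k(\A^S)$, then $\cJ_\phi=0$ on $\wt T(F_S)$.
\end{Prop}

\begin{proof}
Suppose first that $k\ge2$. We use \eqref{eq:ct} and \eqref{eq:comm} with $j=k-1$. For $t\in\wt T$, the functions $W_\phi(t\,\cdot)$, $W^0_\phi(t\,\cdot)$ and $\cJ_\phi(t\,\cdot)$ satisfy \eqref{eq:comm}.

\emph{Step 1: the choice of data at $S$.} Let $Y$ be the abelian group with roots $e_1-e_i$, $i\geq 2$. Let $Y^+$ be the group with roots $e_1+e_i$, $i\ge1$. Then $N=Y^+Y$. Average $\phi$ against $\psi_a^{-1}$ over a ball in $x_{e_1-e_2}(F_S)$, then over a ball in $x_{e_1-e_3}(F_S)$, and so on up to $e_1-e_k$. Take each ball large in terms of the vector already obtained. Call the result $\phi'$. For large balls and suitable measures,
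\begin{equation}\label{eq:J}
\int_{Y^+(F_S)}W^0_{\phi'}(g\,w_S\,y^+)\,dy^+=\cJ_\phi(g).
\end{equation}

We claim that
\begin{equation}\label{eq:van}
W_{\phi'}(h(t)xg)=0\qquad\text{for }t\in F_S^\times,\quad x\in F_S^{k-1}\text{ with }x_k=0,\quad g\in\wt G_k(\A^S).
\end{equation}
By \eqref{eq:comm}, the last average gives zero unless $x_{k-1}$ is so small that it fixes the preceding vector. In that case both $x_{k-1}$ and the last average can be dropped. The earlier averages remove $x_{k-2},\dots,x_2$ in the same way. Finally, $W_\phi(h(t)x_{\alpha_1}(c)g)=\psi(tc)W_\phi(h(t)g)$. So the first average gives zero unless $t$ is close to $1$, and then we are left with $W_\phi(g)=0$. This proves \eqref{eq:van}.

Let $\Phi=\Phi_S\otimes\Phi^S\in\mathcal S(\A)$, where $\Phi_S$ is the characteristic function of a very small neighborhood of $0$. Let $\Sigma$ be a finite set of places containing $S$, $S_0$ and the infinite places, outside which $\phi$ and $\Phi$ are unramified. In case (ii) we take $\Sigma$ to consist of $S$ and the infinite places.

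\emph{Step 2: descent to $H$.} On $\wt H^{(n')}(\A)$ put
\[
\varphi=\FJ_{k-1}(\phi',\Phi),\qquad f(g)=\int_{\A^{k-1}}W^0_{\phi'}(xg)\,\ol{\omega(g)\Phi(x_k)}\,dx.
\]
Moving $h(t)$ past $x$ gives the factor $|t|^{1-k}$, and the Weil representation gives $|t|^{1/2}$. So $f(h(t)g)=|t|^{1+s}f(g)$ for $t\in\A^{\times2r}$. By \eqref{eq:ct},
\[
\varphi_N(g)-f(g)=\int_{\A^{k-1}}\sum_{\xi\in F^\times}W_{\phi'}(h(\xi)xg)\,\ol{\omega(g)\Phi(x_k)}\,dx.
\]
This vanishes on $\wt T(F_S)\wt H(\A^S)$. Indeed, after moving the torus element to the left of $x$, the $S$-component of $x_k$ lies in the support of $\Phi_S$. It then fixes $\phi'$, and \eqref{eq:van} applies.

Next let $g=h(t)g_0$, with $t$ large in the Archimedean ray and $g_0$ in a compact set. The argument for (E1), followed by the same argument for $x_{\alpha_1}(c)$, bounds $W_{\phi'}(h(\xi t)xg_0)$ by a fixed power of $|t|$ times a Schwartz--Bruhat function of $(\xi t,x)$. So $\varphi_N-f$ is rapidly decreasing on Siegel sets. So is $\varphi-\varphi_N$, by uniform moderate growth.

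Lemma \ref{lem:sl2} now gives $M_{\Sigma\smallsetminus S}M_Sf=0$ on $\wt T(F_S)\wt H(F_{\Sigma\smallsetminus S})$. For $v\in\Sigma\smallsetminus S$, the operator $M_v$ is injective on the principal series in question. At a complex place this holds because they are irreducible for $0<s<1$. A finite place occurs only in case (i), where \eqref{eq:planch} is finite and nonzero. Hence
\begin{equation}\label{eq:MS}
M_Sf(t)=0\qquad\text{for }t\in\wt T(F_S).
\end{equation}

\emph{Step 3: computation of $M_Sf$.} In the integral for $f(t\,w_S\,n(y))$, move $t$ to the left of $x$. At $S$ we have $x\,w\,n(y)=w\,y^+$, where $y^+$ runs over $Y^+(F_S)$ as $(x,y)$ varies. Since $\phi'$ is adapted, only a compact set of $(x,y)$ contributes, and this set does not depend on $\Phi$. On it, $\omega(w\,n(y))\Phi_S(x_k)$ is a nonzero constant once the support of $\Phi_S$ is small enough. By \eqref{eq:J} and (E1), equation \eqref{eq:MS} becomes
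\[
\int_{F_{\Sigma\smallsetminus S}^{k-1}}\cJ_\phi(tx)\,\ol{\Phi_{\Sigma\smallsetminus S}(x_k)}\,dx=0.
\]
This holds for every $\Phi_{\Sigma\smallsetminus S}$ and for every translate of $\phi$ by $\wt G_k(F_{\Sigma\smallsetminus S})$. By (E2), $\cJ_\phi(t)=0$.

\emph{The case $k=1$.} Let $\phi'$ be the average of $\phi$ against $\psi_a^{-1}$ over a large ball in $N(F_S)$. For $t\in F_S^\times$ and $g\in\wt G_1(\A^S)$, the value $W_{\phi'}(h(t)g)$ is zero unless each $t_v$ is close to $\pm1$. In that case it is a multiple of $W_\phi(g)=0$. Put $\varphi=\phi'\,\ol{\theta_\Phi}$ and $f(g)=\phi'_N(g)\ol{\omega(g)\Phi(0)}$. Then
\[
\varphi_N(g)-f(g)=\sum_{\xi\in F^\times}W_{\phi'}(h(\xi)g)\,\ol{\omega(g)\Phi(\xi)},
\]
and Step 2 gives \eqref{eq:MS} for any $\Phi_S$. Take $\Phi_S$ to be the characteristic function of a very small neighborhood of $1$, and take $\Phi^S(0)\ne0$. On the relevant compact set, $\omega(w\,n(y))\Phi_S(0)$ is a nonzero constant times $\psi(ay)$. So $M_Sf(t)$ is a nonzero multiple of $\cJ_\phi(t)$.
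\end{proof}

\subsection{Proof of Theorem \ref{thm:main}(2): case $k<l$}

We prove a stronger statement, which is needed for $k=l$.

\begin{Def}
An automorphic representation $\pi$ of $\wt G_k(\A)$ is \emph{$S$-faithful} if every $\phi\in\pi$ with $W_\phi=0$ on $\wt G_k(\A^S)$ has zero image in $\pi_{U(F_S),\psi_a}$. We use the same term for $\wt{\GL}_k$.
\end{Def}

\begin{Thm}\label{thm:faithful}
For $k<l$, the representation $\Theta_k$ is $S$-faithful for every $S$. In particular, taking $S$ empty, it is globally $\psi_a$-generic.
\end{Thm}

\begin{proof}
We use induction on $k$, the case $k=0$ being trivial. Let $\phi\in\Theta_k$ satisfy $W_\phi=0$ on $\wt G_k(\A^S)$. We may assume that $\phi$ is adapted. By Proposition \ref{prop:theta}, case (i) of Proposition \ref{prop:key} applies with $n'=2r$ and
\[
s=\frac12-\frac kr\ge\frac3{2r}.
\]
The extra condition for $k=1$ holds because $\tau(-1)=1$. Applying the proposition to all translates of $\phi$ by $\wt G_k(\A^S)$, we get $\cJ_\phi=0$ on $\wt T(F_S)\wt G_k(\A^S)$.

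For $g\in\wt G_k(\A^S)$, consider the function
\[
\phi^g(m)=\int_{N(F_S)}\phi_N(m\,g\,w_S\,u)\,\psi_a^{-1}(u)\,du,\qquad m\in\wt M(\A).
\]
It belongs to a twist of $\Theta_1^{\GL}\otimes\Theta_{k-1}$. Its Whittaker function on $\wt T(\A)\wt G_{k-1}(\A^S)$ is $m\mapsto\cJ_\phi(mg)=0$. By induction, $\phi^g$ has zero image in the $(U_{k-1}(F_S),\psi_a)$-coinvariants.

Write $\phi=\sum_i\phi_{S,i}\otimes\phi_i^S$ with the $\phi_i^S$ linearly independent, and view the $\phi_i^S$ as sections induced from $P$. Let
\[
\xi_i\in\bigotimes_{v\in S}\Xi_v^k\subset\bigotimes_{v\in S}(V_v\otimes\Xi_v^{k-1})
\]
be the image of $\phi_{S,i}$. Computing the Jacquet integral in stages shows that the image of $\phi^g$ is $\sum_i\xi_i\otimes\phi_i^S(g)$, up to the action of $\sw$ on the factors $V_v$. This vanishes for all $g$, so all $\xi_i$ are zero.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}(2): case $k=l$}

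Now $s=\frac12-\frac lr=\frac1{2r}$. By case (ii) of Proposition \ref{prop:key}, it suffices to find $S\supset S_0$ and an adapted $\phi\in\Theta_l$, unramified at the finite places outside $S$, such that $\cJ_\phi\ne0$ on $\wt T(F_S)$.

By Theorem \ref{thm:main}(1), the space $\Upsilon_v\subset\Xi_v^{l-1}$ is nonzero at every finite place. By Lemma \ref{lem:tame}, it equals $\Xi_v^{l-1}$ for $v\notin S_0$. For $v\in S_0$, choose $\phi'_v\in\Theta_{l-1,v}$ whose image is a nonzero vector of $\Upsilon_v$. Since $\Theta_{l-1}$ is $S_0$-faithful, these vectors extend to a pure tensor $\phi'\in\Theta_{l-1}$ with $W_{\phi'}(1)\ne0$. The values at $1$ of the sections in $\Theta_{l,\infty}$ are dense in $\Theta_{l-1,\infty}$. So we may assume that $\phi'_\infty=\phi_\infty(1)$ for some $\phi_\infty\in\Theta_{l,\infty}$.

Take $S\supset S_0$ so large that $\phi'$ is unramified at the finite places outside $S$, and that $S$ generates the class group of $F$. Fixing the components of $\phi'$ outside $S$ turns the Whittaker coefficient into a linear form $\lambda$ on $\otimes_{v\in S}\Xi_v^{l-1}$. By construction, $\lambda$ is nonzero on $\otimes_{v\in S}\Upsilon_v$. Hence there is $\xi\in\otimes_{v\in S}\Xi_v^l$ with
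\[
\nu=(1\otimes\lambda)\xi\ne0\qquad\text{in }\otimes_{v\in S}V_v.
\]

Let $\phi\in\Theta_l$ be adapted, with image $\xi$ at $S$, with component $\phi_\infty$ at infinity, and unramified elsewhere. Up to a power of $|t|$, the function $\cJ_\phi(t)$ is the restriction to $\wt T(F_S)$ of the form in $\Theta_1^{\GL}$ which has component $\sw\nu$ at $S$ and is unramified elsewhere. This form is nonzero. It is determined by its restriction to $\wt T(F_S)$, because
\[
\A^\times=F^\times F_S^\times F_\infty^\times\prod_{v\notin S,\ v\nmid\infty}\mathfrak o_v^\times.
\]
Thus $\cJ_\phi\ne0$ on $\wt T(F_S)$, and Theorem \ref{thm:main}(2) follows. \qed

\section{The nilpotent orbit}\label{sec:orbit}

By (O1), it remains to show that $\cO_k$ occurs in $\Theta_k$.

\subsection{The descent}

Friedberg and Ginzburg \cite{FG17} studied the descent $\FJ_l$ of $\Theta_k$ under the assumption that their conjecture holds. We now show directly that it is generic.

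\begin{Prop}\label{prop:descent}
Let $0\le m<l$ and $a,b\in F^\times$, and form $\FJ_l$ using $a$. Then there are $\phi\in\Theta_{l+m}$ and $\Phi$ such that $\FJ_l(\phi,\Phi)$ has a nonzero $\psi_b$-Whittaker coefficient.
\end{Prop}

\begin{proof}
For $m=0$ this is Theorem \ref{thm:main}(2). Let $m\ge1$ and $k=l+m$, and put $\varphi=\FJ_l(\phi,\Phi)$. By (O1), the sum over $\xi$ in \eqref{eq:ct} vanishes. Proposition \ref{prop:theta} then gives, for $t\in\A^{\times2r}$,
\[
\varphi_N(h(t)g)=|t|^{(k-k/r)-l+1/2}\varphi_N(g)=|t|^{m+s-1/2}\varphi_N(g),\qquad s=\frac{l+1-m}r.
\]
Since $1\le m<l$, we have $1/r<s<1$.

Let $\cW(g)$ be the $\psi_b$-Whittaker coefficient of $\FJ_l((g\phi)_{N_k},\Phi_2)$. By Proposition \ref{prop:theta} and induction on $m$, we have $\cW(1)\ne0$ for some $\phi$ and $\Phi_2$. For $\Phi=\Phi_1\otimes\Phi_2$, formula \eqref{eq:ct} reads
\[
W^0_\varphi(1)=\int_{\A^l}\cW(x)\,\ol{\Phi_1(x_{l+1})}\,dx.
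\]
By (E2), this is nonzero for some $\Phi_1$ and some translate of $\phi$. Now apply case (i) of Proposition \ref{prop:key} to $\varphi$, with $n=2r$, with $S$ empty, and with $b$ in place of $a$. It gives $W_\varphi\ne0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}(3)}

We first treat $k_0<r$. There are three cases.
\begin{itemize}
\item If $k_0\le l$, the orbit $(2k_0)$ occurs in $\Theta_{k_0}$ by Theorem \ref{thm:main}(2).
\item If $l<k_0<2l$, the orbit $(2l,2k_0-2l)$ occurs by Proposition \ref{prop:descent} and (O2).
\item If $k_0=2l$, take the constant term along the Siegel parabolic subgroup. The representation $\Theta^{\GL}_{2l}$ is generic by Corollary \ref{cor:GL}. So $(2l,2l)$ occurs, by Proposition \ref{prop:theta} and (O3).
\end{itemize}

Now let $k=cr+k_0$. Take the constant term of $\Theta_k$ along the parabolic subgroup with Levi part $\GL_r^c\times G_{k_0}$. Follow it by the Whittaker coefficient on each $\GL_r$ and by a nonzero coefficient of $\Theta_{k_0}$ attached to $\cO_{k_0}$. The result is nonzero, by Proposition \ref{prop:theta} and Corollary \ref{cor:GL}. A regular nilpotent element of $\mathfrak{gl}_r\subset\mathfrak{sp}_{2r}$ has type $(r,r)$. The nilpotent element of our coefficient therefore has type $(r^{2c})\cup\cO_{k_0}=\cO_k$. By (O3), this orbit occurs in $\Theta_k$. \qed

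\begin{Rem}
If $k\not\equiv-1\pmod r$, the rational orbits in $\cO_k$ are indexed by one square class for each even part. Since $a$ and $b$ were arbitrary, all of them occur. If $k\equiv-1\pmod r$, the proof gives the split one. We do not address the Descent Conjecture of \cite{FG21}, which is a separate hypothesis of that paper.
\end{Rem}

\appendix

\section{Kirillov models for the Siegel Levi subgroup}\label{app}

The argument here is that of \cite[Theorem II.2.5]{KP} and \cite[Section 6]{Cai21}. We include it because $\wt{\GL}_k$ is not one of the covers of \cite{KP}. In this appendix $U$ is the maximal unipotent subgroup of $\GL_k$, with Whittaker character $\psi$, and $\mathcal P$ is the mirabolic subgroup.

\begin{Lem}\label{lem:GL}
If $S$ is a nonempty finite set of finite places, then every automorphic representation $\pi$ of $\wt{\GL}_k(\A)$ is $S$-faithful.
\end{Lem}

\begin{proof}
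The bottom piece of the Bernstein--Zelevinsky filtration at the places of $S$ is an embedding of $\wt{\mathcal P}(F_S)$-modules
\[
\iota:\ind_{\mu_rU(F_S)}^{\wt{\mathcal P}(F_S)}\big(\pi_{U(F_S),\psi}\big)\hookrightarrow\pi.
\]
The image of $\iota(f)$ in $\pi_{U(F_S),\psi}$ is $f(1)$. The source has zero Jacquet module along the unipotent radical of every proper standard parabolic subgroup. See \cite[Section 5]{BZ} and \cite[Appendix A]{Cai21}. The proof is Fourier analysis on unipotent groups, and is the same for covers.

Suppose that $W_\phi=0$ on $\wt{\GL}_k(\A^S)$, but that $\phi$ has nonzero image $\xi$ in $\pi_{U(F_S),\psi}$. Choose $f\ne0$ with values in $\bC\xi$, and put $\phi'=\iota(f)\neq 0$. On $\wt{\mathcal P}(F_S)\wt{\GL}_k(\A^S)$, the function $W_{\phi'}$ vanishes, and so do all proper constant terms of $\phi'$. The Fourier expansion along the mirabolic subgroup \cite{Sha} gives $\phi'=0$ on this set. By weak approximation, $\GL_k(F)\wt{\GL}_k(\A^S)$ is dense in $\wt{\GL}_k(\A)$. So $\phi'=0$, a contradiction.
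\end{proof}

\begin{Cor}\label{cor:GL}
For $k\le r$, the representation $\Theta_k^{\GL}$ is globally generic. Moreover, Proposition \ref{prop:unique} holds.
\end{Cor}

\begin{proof}
The first assertion follows from Lemma \ref{lem:GL} and Proposition \ref{prop:B}. For the second, let $S$ contain the given place, the places dividing $r$, and those where $\psi$ is ramified. Outside $S$, each $\Theta^{\GL}_{r,v}$ has at most one Whittaker functional up to scalars. This is Lemma \ref{lem:tame} at the finite places, and \cite{Sha} at the complex places, where the cover splits. So the global Whittaker coefficient factors as $\lambda_S\otimes\lambda^S$, with $\lambda_S$ a linear form on $\otimes_{v\in S}\Lambda^r_v$. By Lemma \ref{lem:GL}, $\lambda_S$ is injective. Each $\Lambda_v^r$ is nonzero, so each is a line.
\end{proof}

\begin{thebibliography}{GGS21}

\bibitem[BZ]{BZ} I. N. Bernstein and A. V. Zelevinsky, \emph{Representations of the group $GL(n,F)$, where $F$ is a non-Archimedean local field}, Russian Math. Surveys 31 (1976).

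\bibitem[BBB]{BBB} B. Brubaker, V. Buciumas and D. Bump, \emph{A Yang--Baxter equation for metaplectic ice}, Commun. Number Theory Phys. 13 (2019).

\bibitem[Cai19]{Cai19} Y. Cai, \emph{Fourier coefficients for theta representations on covers of general linear groups}, Trans. Amer. Math. Soc. 371 (2019), 7585--7626.

\bibitem[Cai21]{Cai21} Y. Cai, \emph{Quaternionic Speh representations}, arXiv preprint, December 2021.

\bibitem[CS]{CS} W. Casselman and J. Shalika, \emph{The unramified principal series of $p$-adic groups II. The Whittaker function}, Compositio Math. 41 (1980).

\bibitem[FG17]{FG17} S. Friedberg and D. Ginzburg, \emph{Theta functions on covers of symplectic groups}, Bull. Iranian Math. Soc. 43 (2017); arXiv:1601.04970.

\bibitem[FG20]{FG20} S. Friedberg and D. Ginzburg, \emph{Classical theta lifts for higher metaplectic covering groups}, Geom. Funct. Anal. 30 (2020); arXiv:2006.09305.

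\bibitem[FG21]{FG21} S. Friedberg and D. Ginzburg, \emph{On the Whittaker range of the generalized metaplectic theta lift}, arXiv:2109.05099.

\bibitem[Gao]{Gao} F. Gao, \emph{Distinguished theta representations for certain covering groups}, Pacific J. Math. 290 (2017).

\bibitem[GT]{GT} F. Gao and W.-Y. Tsai, \emph{On the wavefront sets associated with theta representations}, Math. Z. 301 (2022).

\bibitem[GRS03]{GRS03} D. Ginzburg, S. Rallis and D. Soudry, \emph{On Fourier coefficients of automorphic forms of symplectic groups}, Manuscripta Math. 111 (2003).

\bibitem[GRS11]{GRS11} D. Ginzburg, S. Rallis and D. Soudry, \emph{The descent map from automorphic representations of $GL(n)$ to classical groups}, World Scientific, 2011.

\bibitem[GGS17]{GGS17} R. Gomez, D. Gourevitch and S. Sahi, \emph{Generalized and degenerate Whittaker models}, Compos. Math. 153 (2017).

\bibitem[GGS21]{GGS21} R. Gomez, D. Gourevitch and S. Sahi, \emph{Whittaker supports for representations of reductive groups}, Ann. Inst. Fourier 71 (2021); arXiv:1610.00284.

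\bibitem[JL]{JL} D. Jiang and B. Liu, \emph{On special unipotent orbits and Fourier coefficients for automorphic forms on symplectic groups}, J. Number Theory 146 (2015); arXiv:1309.6238.

\bibitem[KOW]{KOW} E. Karasiewicz, E. Okada and R. Wang, \emph{The stable wave front set of theta representations}, arXiv:2411.02073.

\bibitem[KP]{KP} D. Kazhdan and S. J. Patterson, \emph{Metaplectic forms}, Publ. Math. IH\'ES 59 (1984), 35--142.

\bibitem[KR]{KR} S. Kudla and S. Rallis, \emph{Ramified degenerate principal series representations for $Sp(n)$}, Israel J. Math. 78 (1992).

\bibitem[MW]{MW} C. M{\oe}glin and J.-L. Waldspurger, \emph{Spectral decomposition and Eisenstein series}, Cambridge University Press, 1995.

\bibitem[Sha]{Sha} J. Shalika, \emph{The multiplicity one theorem for $GL_n$}, Ann. of Math. 100 (1974).

\bibitem[Skl]{Skl} E. K. Sklyanin, \emph{Boundary conditions for integrable quantum systems}, J. Phys. A 21 (1988).

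\bibitem[Szp]{Szp} D. Szpruch, \emph{On Shahidi local coefficients matrix}, Manuscripta Math. 159 (2019); arXiv:1609.08122.

\bibitem[Zag]{Zag} D. Zagier, \emph{The Rankin--Selberg method for automorphic functions which are not of rapid decay}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. 28 (1981).

\end{thebibliography}

\end{document}
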